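\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Act}{\mathfrak{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Egs}{E_{\mathrm{gs}}}
\newcommand{\wick}[1]{{:}#1{:}}
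\newcommand{\step}[1]{\par\medskip\textsc{$\bullet$ #1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Weighted geodesics and false vacuum decay]{Weighted geodesics and the decay of a false vacuum\\ in a quantum field model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a scalar quantum field on the line, with a compactly supported polynomial self-interaction, whose classical energy $U\ge0$ has two wells. The vacuum of one well lies above that of the other by an amount which suffices to emit one particle, but not to create two quanta. Outside a discrete set of values of this amount, we prove that the upper vacuum decays exponentially in real time, at the rate $\exp(-(2d_K+o(1))/\hbar)$. Here $d_K$ is the distance between the wells in $L^2(\R)$ for the weight $K=\sqrt{2U}$. In particular, the upper vacuum produces no embedded eigenvalue. The metric method for heteroclinic connections provides a minimizing geodesic. Its length gives the exponent, and its shape gives the amplitude of the emitted particle, which is what allows us to bound the rate from below.
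\end{abstract}

\maketitle

\section{Introduction}

A false vacuum is a state of a quantum field which is classically stable, but can lose energy by tunnelling. Consider a scalar field on the line, with potential energy
\begin{equation}\label{U}
U(v)=\int_\R\Big(\frac12|v'|^2+\frac{m^2}{2}v^2+g(x)P(v)\Big)\d x,
\end{equation}
normalized to vanish at the false vacuum. The prediction of \cite{KOV,Coleman,CC} is that the corresponding state $\psi$ obeys the law
\begin{equation}\label{law}
|\langle\psi,e^{-itH}\psi\rangle|^2\simeq e^{-\Gamma t},\qquad \Gamma=e^{-(2S+o(1))/\hbar},
\end{equation}
where $\hbar H$ is the Hamiltonian and $S$ is the least value of
\begin{equation}\label{length}
\int K(c(t))\,\|\dot c(t)\|_{L^2}\d t,\qquad K=\sqrt{2U},
\end{equation}
among curves $c$ which cross the barrier. The usual derivation is a formal analytic continuation of an integral in imaginary time.

With finitely many degrees of freedom, such statements belong to the theory of shape resonances \cite{HS,CDKS}, and \eqref{length} is the Agmon length, which also governs the splitting of double wells \cite{SimonT}. Much less is known for fields. Resonances of atoms weakly coupled to a free field are well understood \cite{BFS}, but their widths are visible in perturbation theory. For lattice systems, \cite{YSL} gives lower bounds on the lifetime of metastable states.

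The work closest to ours is that of Aida \cite{Aida}, who studies the quantization of \eqref{U} when $g$ has compact support and $U\ge0$ has finitely many nondegenerate zeros. Each well carries a harmonic vacuum energy, and he proves that the ground state energy converges to the smallest of them. For a symmetric double well he bounds the splitting from above by $e^{-(S-o(1))/\hbar}$. He also observes that a well lying at least $m$ above the lowest one falls into the essential spectrum, and leaves open whether embedded eigenvalues arise in this way. This is the situation in which a vacuum can decay irreversibly, by radiation. To our knowledge, \eqref{law} has not been proved in this or in any other self-interacting field theory.

The aim of this paper is to prove \eqref{law} in Aida's model, with two wells and an optional external field of order $\hbar$. We assume that the difference $\En$ between the two vacuum energies satisfies $m<\En<2\gamma$, where $\gamma$ is the lowest frequency of the lower well, and that it avoids a discrete set.

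Our starting point is the metric method of Monteil and Santambrogio \cite{MS}. They regard a function of two variables as a curve in an $L^2$ space, replace its action by the length \eqref{length}, and recover compactness by projecting onto a ``funnel'' of functions with prescribed decay. Here the funnel is the set of functions lying between the two wells. The method yields a connection $u$ whose action is the distance $S$, and shows that an excursion which approaches the lower well and comes back costs almost $2S$. These two facts force the Euclidean field to follow $u$ on its first passage from one well to the other.

Two difficulties remain. First, an approximate eigenvector with error $e^{-S/\hbar}$ only controls times up to $e^{S/\hbar}$, the square root of the lifetime, and never shows that anything decays. We use the field equation to reduce the low energy spectral problem, exactly, to a single level coupled to a one-dimensional Schr\"odinger operator. Second, the exponentially small coupling must be computed with a small \emph{relative} error, although the reduction has errors which are powers of $\hbar$. We achieve this through a relaxation estimate with an almost sharp rate, which combines direct and reverse hypercontractivity. The coupling turns out to be a Laplace transform taken along $u$, and the monotonicity of $u$ shows that the resulting emission amplitude has only isolated zeros.

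Several other ideas are borrowed. The use of path space large deviations for tunnelling is due to Simon \cite{SimonT}; a decomposition into passages, in finite dimension, appears in \cite{Shapiro}. The projection of Section \ref{secDecay} is of the kind introduced by Mori \cite{Mori}. The picture of a golden rule quadratic in the tunnelling amplitude is familiar from dissipative two-state systems \cite{Leggett}.

The paper is organized as follows. Section \ref{secGeo} solves the geodesic problem. Section \ref{secModel} introduces the quantum model, states the main theorem and treats the harmonic approximation. Section \ref{secPassage} describes the first passage, and Section \ref{secDecay} returns to real time. Appendix \ref{appA} checks the assumptions for a quartic interaction, and Appendix \ref{appB} proves a large deviation bound in operator norm.

Our setting is more restrictive than that of \cite{Coleman}. We do not treat bubble nucleation in the translation invariant theory, nor the range $\En\ge2\gamma$, and we do not compute the prefactor of $\Gamma$. The main results are:
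\begin{itemize}
\item the exponential law in \eqref{law}, uniformly for all $t\ge0$, with matching upper and lower bounds on the exponent of $\Gamma$ (Theorem \ref{main});
\item the absence of embedded eigenvalues near the energy of the upper well (Theorem \ref{main});
\item a family of $\phi^4$ models for which this holds at every $\En\in(m,2m)$ (Corollary \ref{quartic}).
\end{itemize}

\section{Weighted geodesics between two classical vacua}\label{secGeo}

Let $m>0$, let $g\in C_c^\infty(\R)$ be nonnegative and nonzero, and let $P$ be a real polynomial of even degree at least $4$ with positive leading coefficient. We call $\Lambda$ the convex hull of the support of $g$. Unlabelled norms and scalar products are those of $L^2$. We define $U$ by \eqref{U} on $H^1(\R)$, extend it by $+\infty$ to $L^2(\R)$, and assume:
\begin{description}
\item[(A1)] $U\ge0$, and $U$ has exactly two zeros $a_-$ and $a_+$;
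\item[(A2)] the spectrum of $A_\pm:=-\partial_x^2+m^2+gP''(a_\pm)$ has a positive infimum $\gamma_\pm^2$.
\end{description}
We write $A=A_-$ and $\gamma=\gamma_-\in(0,m]$. The identity
\begin{equation}\label{lattice}
U(v_1\wedge v_2)+U(v_1\vee v_2)=U(v_1)+U(v_2)
\end{equation}
shows that $a_-\wedge a_+$ is a zero of $U$, so the wells are ordered. They solve the same second order ODE and hence cannot touch. After changing the sign of the field if necessary, we have $a_-<a_+$.

\medskip
\paragraph{\bf Length and action}
Let $d_K$ be the infimum of \eqref{length} over piecewise locally absolutely continuous curves in $L^2(\R)$ with given endpoints, and set $S:=d_K(a_+,a_-)$. A \emph{path} is a function $w(t,x)$ belonging to $H^1(I\times\R)$ for every compact interval $I$. We set
\[
\|w\|_I^2=\int_{I\times\R}|\nabla w|^2+m^2w^2,\qquad
\Act_I(w)=\int_I\Big(\frac12\|\dot w\|^2+U(w)\Big)\d t=\frac12\|w\|_I^2+\int_{I\times\R}gP(w),
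\]
and $\Act=\Act_\R$. Young's inequality gives $d_K(w(s),w(t))\le\Act_{[s,t]}(w)$.

If $U(v_n)\to0$, a subsequence converges weakly in $H^1$ to a well, and then strongly, because $\int gP(v_n)$ converges. Thus $U$ is bounded from below away from the wells. It follows that $S>0$, and that a path of finite action converges in $L^2$ to a well at each end. A \emph{connection} is a path with limits $a_+$ at $-\infty$ and $a_-$ at $+\infty$.

The sublevel sets of $\Act_I$ are weakly compact. Suppose that the compact intervals $J_n$ increase to $\R$, and that $\mathcal P_n$ is a decreasing sequence of sets of paths, each defined by a sequentially weakly closed condition on $J_n$. A diagonal extraction gives
\begin{equation}\label{exhaust}
\inf_{\mathcal P_n}\Act_{J_n}\ \uparrow\ \inf_{\bigcap_n\mathcal P_n}\Act,\quad\text{and the last infimum is attained if it is finite.}
\end{equation}

\paragraph{\bf The minimal connection}
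We use the following case of the existence theorem in \cite[Section 4]{MS}.

\begin{theorem}[Monteil--Santambrogio]\label{MSthm}
Let $U$ be a lower semicontinuous function from a Hilbert space to $[0,+\infty]$, with exactly two zeros, at finite $d_K$-distance. Suppose that this distance is unchanged when curves are confined to a set $F$ whose intersections with the sublevel sets of $U$ are compact. Then the zeros are joined by a locally absolutely continuous curve, defined on $\R$, whose action equals their distance.
\end{theorem}

\begin{prop}\label{instanton}
There is a connection $u$ with $\Act(u)=S$, and every such connection is a translate $u_\tau=u(\cdot-\tau)$. It is strictly decreasing in $t$, and for every $\gamma'<\gamma$,
\[
\|u(t)-a_-\|+\|u(t)-a_-\|_{L^\infty}\le Ce^{-\gamma't}\qquad(t\ge0).
\]
\end{prop}

\begin{proof}
\textsc{$\bullet$ Step 1: existence.} Take the funnel $F=\{a_-\le v\le a_+\}$, with projection $\mathsf pv=a_-\vee(v\wedge a_+)$. This map is $1$-Lipschitz in $L^2$, and $U(\mathsf pv)\le U(v)$ by \eqref{lattice}. Hence it increases neither lengths nor actions. The sets $F\cap\{U\le c\}$ are closed, bounded in $H^1$ and dominated by an $L^2$ function, so they are compact. The segment between the wells has finite length, and Theorem \ref{MSthm} applies.

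\step{Step 2: uniqueness.} We use the classical comparison argument of Aubry--Mather theory. A minimizer solves $-\Delta u+m^2u+gP'(u)=0$ and is $C^1$. The maximum and the minimum of two minimizers are connections whose actions add up to $2S$, so both are solutions. By the strong maximum principle, two minimizers are equal or strictly ordered. Put
\[
X(w)=\int_{[0,1]\times\R}gw.
\]
The continuous map $\tau\mapsto X(u_\tau)$ is therefore injective, and it goes from $X(a_-)$ to $X(a_+)$. So it is increasing, and $u$ decreases strictly in $t$. Any other minimizer has a translate on which $X$ takes the value $X(u)$, and this translate equals $u$.

\step{Step 3: decay.} The bounded function $w=u-a_-$ satisfies
\begin{equation}\label{weq}
\ddot w=Aw+\mathsf n(u),\qquad \mathsf n(v):=g\big(P'(v)-P'(a_-)-P''(a_-)(v-a_-)\big).
\end{equation}
Since $|\Delta w|\le C|w|$, interior $H^2$ estimates give $\|w(t)\|_{L^\infty}\le C\|w\|_{L^2((t-1,t+1)\times\R)}$, which tends to $0$ as $t\to+\infty$. For $y=\|w(t)\|$ and large $t$ we get $yy''\ge\langle w,\ddot w\rangle\ge\gamma'^2y^2$. The maximum principle gives the bound on $y$, and the $L^\infty$ bound follows.
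\end{proof}

\begin{lemma}\label{return}
Let $w_n$ be paths with both limits equal to $a_+$, which converge weakly to $a_-$ in $H^1(I\times\R)$ for some interval $I$. Then $\liminf\Act(w_n)\ge2S$.
\end{lemma}

\begin{proof}
By Rellich's theorem and domination, $\mathsf pw_n\to a_-$ in $L^2(I\times\R)$. Choose $t_n\in I$ such that $v_n=\mathsf pw_n(t_n)$ is bounded in $H^1$ and tends to $a_-$ in $L^2$. Since $K$ is bounded on the segments $[v_n,a_-]$, we have $d_K(v_n,a_-)\to0$. Thus $\Act(w_n)\ge\Act(\mathsf pw_n)\ge2d_K(a_+,v_n)\to2S$.
\end{proof}

\paragraph{\bf The wave emitted by the connection}
By Proposition \ref{instanton}, the function
\[
b_E:=\int_\R e^{Et}\,\mathsf n(u(t))\d t\in L^2(\Lambda)
\]
is analytic in the strip $0<\re E<2\gamma$. Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $\Lambda$, and let $G(z)=\chi(A-z)^{-1}\one_\Lambda$ for $\im z>0$. Its kernel is built from the two Jost solutions, whose Wronskian does not vanish for real $z>m^2$. Hence $G(z):L^2\to H^1$ extends norm continuously to $(m^2,\infty)$, where it gives the outgoing solution. We define
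\[
\sigma(E)=\im\langle b_E,G(E^2)b_E\rangle,\qquad \mathcal X=\{E\in(m,2\gamma):\sigma(E)=0\}.
\]
Translating $u$ multiplies $b_E$ by a positive number, so $\mathcal X$ depends only on $m$, $g$ and $P$.

\begin{lemma}\label{emission}
We have $\sigma\ge0$. If $E\in\mathcal X$, then $\int b_Ey=0$ for every solution of the ODE $(A-E^2)y=0$. The set $\mathcal X$ has no accumulation point in $[m,2\gamma)$.
\end{lemma}

\begin{proof}
Let $k=\sqrt{E^2-m^2}$. The outgoing solution of $(A-E^2)f=b_E$ equals $c_\pm e^{ik|x|}$ on the two sides of $\Lambda$, and Green's formula gives $\sigma(E)=k(|c_+|^2+|c_-|^2)$. If this vanishes, then $f$ has compact support, and an integration by parts gives $\int b_Ey=0$.

Solutions $y$ with fixed Cauchy data are entire in $E$. If $\mathcal X$ accumulated in $[m,2\gamma)$, this orthogonality would therefore hold for all $E\in(0,2\gamma)$. For $E<\gamma$, the formula for the Green function would then show that $(A-E^2)^{-1}b_E$ vanishes outside $\Lambda$. But by \eqref{weq} this function equals $-\int e^{Et}(u(t)-a_-)\d t$, which is negative everywhere.
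\end{proof}

\section{True and false vacua of the $P(\phi)_2$ Hamiltonian}\label{secModel}

\subsection{The model and the main theorem}

We write $\hbar=\ve^2$ and refer to \cite{SimonB} for the construction of the model. Let $\omega=(-\partial_x^2+m^2)^{1/2}$, let $\mu$ be the centred Gaussian measure with covariance $(2\omega)^{-1}$, and let $H_0=\mathrm d\Gamma(\omega)$ be the free Hamiltonian on $L^2(\mu)$. With Wick powers taken relative to $\mu$, and for fixed $\beta\in\R$, set
\[
H_\ve=H_0+\ve^{-2}\int g\,\wick{P(\ve\phi)}\d x+\beta\ve\,\phi(g).
\]
Up to normalization, $\beta=0$ gives the operator of \cite{Aida}.

Let $\mu_\pm$ be the centred Gaussian measure with covariance $(2A_\pm^{1/2})^{-1}$. It is equivalent to $\mu$, as recalled below. The \emph{harmonic vacuum} $\psi_\pm$ is the square root of the density, with respect to $\mu$, of the translate of $\mu_\pm$ by $a_\pm/\ve$. Its energy $E_\pm$ is defined as $\beta\int ga_\pm$ plus the ground state energy of $H_0+\frac12\int gP''(a_\pm)\wick{\phi^2}$. We assume:
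\begin{description}
\item[(A3)] the difference $\En:=E_+-E_-$ satisfies $m<\En<2\gamma$.
\end{description}
The number $\En$ does not depend on $\ve$, and takes every real value as $\beta$ varies.

\begin{theorem}\label{main}
Assume {\bf (A1--3)} and $\En\notin\mathcal X$. There exist numbers $E_\ve\to E_+$ and $\Gamma_\ve>0$ such that
\[
\lim_{\ve\to0}\ \sup_{t\ge0}\big|\langle\psi_+,e^{-itH_\ve}\psi_+\rangle-e^{-itE_\ve-\Gamma_\ve t/2}\big|=0,
\qquad \lim_{\ve\to0}\ve^2\log\Gamma_\ve=-2\,d_K(a_+,a_-).
\]
Moreover, for small $\ve$, the operator $H_\ve$ has no eigenvalue in a fixed neighbourhood of $E_+$.
\end{theorem}

The proof ends in Section \ref{secDecay}. From now on $\ve$ is small, and $c,C$ denote positive constants independent of $\ve$.

\subsection{Path integrals}

Let $\PP$, $\PP_\pm$ be the centred Gaussian measures with covariances $(-\partial_t^2+\omega^2)^{-1}$ and $(-\partial_t^2+A_\pm)^{-1}$. They describe stationary reversible Markov processes $(\phi_t)$ with marginals $\mu$, $\mu_\pm$. We use two standard facts.
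\begin{description}
\item[(G1)] A Gaussian polynomial $Z$ of degree at most $k$ satisfies $\|Z\|_p\le p^{k/2}\|Z\|_2$ for $p\ge2$, and $|Z|>s\|Z\|_2$ has probability at most $Ce^{-cs^{2/k}}$. For such polynomials, convergence in probability is equivalent to convergence in $L^2$ \cite[Chapters 5 and 6]{Janson}.
\item[(G2)] If $h,h'\ge0$ and $(p-1)(q-1)\ge e^{-2mt}$, then $\E[h(\phi_0)h'(\phi_t)]$ is at most $\|h\|_p\|h'\|_q$ when $p,q>1$ \cite{Nelson}, and at least $\|h\|_p\|h'\|_q$ when $0<p,q<1$ \cite{Borell}. The same holds under $\PP_\pm$, with $\gamma_\pm$ in place of $m$.
\end{description}

For $F$ depending on the field during the time interval $I=[s,t]$, define an operator $T_I(F)$ on $L^2(\mu)$, and a norm, by
\[
\langle h,T_I(F)h'\rangle=\E[h(\phi_s)\,F\,h'(\phi_t)],\qquad N_I(F)=\|T_I(|F|)\|.
\]
As a supremum of $L^1$ norms, $N_I$ is monotone and satisfies H\"older's inequality. By the Markov property, $T_{I\cup I'}(FF')=T_I(F)T_{I'}(F')$ for consecutive intervals. H\"older's inequality and {\bf (G2)} give the estimate of \cite{GRS},
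\begin{equation}\label{sandwich}
N_I(F)\le\|F\|_{L^{p_0}(\PP)}\qquad\text{for }|I|\ge1,\quad p_0=2/(1-e^{-m}),
\end{equation}
and its analogue under $\PP_\pm$. The Feynman--Kac--Nelson formula reads
\[
e^{-|I|H_\ve}=T_I(e^{-V_I}),\qquad V_I=\int_{I\times\R}g\big(\ve^{-2}\wick{P(\ve\phi)}+\beta\ve\phi\big).
\]

For $v\in H^{1/2}(\R)$, the operator $(\Theta_vh)(\phi)=h(\phi+v)e^{-\phi(\omega v)-\langle v,\omega v\rangle/2}$ is unitary and preserves positivity. Given $w\in H^1(I\times\R)$, extend it outside $I$ by $e^{-(s-t')\omega}w(s)$ and $e^{-(t'-t)\omega}w(t)$. The Cameron--Martin formula for this extension is
\begin{equation}\label{shift}
T_I(F)=e^{-\|w\|_I^2/2}\;\Theta_{w(s)}^*\,T_I\big(F(\cdot+w)\,e^{-(\phi,w)_I}\big)\,\Theta_{w(t)}.
\end{equation}
Here $(\cdot,\cdot)_I$ is the scalar product associated with $\|\cdot\|_I$.

An \emph{observable} on $I$ is a finite list $Y$ of functions $w\mapsto c_0+\sum_{k=1}^n\int_{I\times\R}c_kw^k$, with $c_0\in\R$ and $c_k\in L^2\cap L^\infty$. We write $Y_\ve$ for the random vector obtained on replacing $w^k$ by $\ve^k\wick{\phi^k}$. The next statement is proved in Appendix \ref{appB}.

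\begin{prop}\label{LD}
Let $I$ be compact, with $|I|\ge1$. Then $\|e^{-V_I}\|_{L^p(\PP)}\le e^{C_p/\ve^2}$ for all $p<\infty$. Observables are sequentially weakly continuous. If $Y$ is an observable, $\mathcal C$ is closed and $Z_\ve$ is bounded in every $L^p(\PP)$, $p<\infty$, then
\[
\limsup_{\ve\to0}\ \ve^2\log N_I\big(Z_\ve\one_{\{Y_\ve\in\mathcal C\}}e^{-V_I}\big)\le-\inf\{\Act_I(w):Y(w)\in\mathcal C\}.
\]
\end{prop}

By weak compactness, this infimum is positive unless $\mathcal C$ contains $Y(a_+)$ or $Y(a_-)$.

\subsection{Expansion around a well}

The operator $A_\pm^{1/2}-\omega$ is Hilbert--Schmidt \cite[Section 3]{Aida}. On the slab $I\times\R$, the squared Cameron--Martin norms of $\PP_\pm$ and $\PP$ are equivalent, and differ by the Hilbert--Schmidt form
\[
\mathfrak q(w)=\int_{I\times\R}gP''(a_\pm)w^2+\sum_{t'\in\partial I}\langle w(t'),(A_\pm^{1/2}-\omega)w(t')\rangle.
\]
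By the Feldman--H\'ajek theorem \cite[Section 6.4]{Bog}, the two measures are equivalent there, with density proportional to $e^{-\wick{\mathfrak q}/2}$. In the same way $\mu_\pm=\Omega_\pm^2\mu$, where $\Omega_\pm$ is proportional to $\exp(-\frac12\wick{\langle\phi,(A_\pm^{1/2}-\omega)\phi\rangle})$. So the density on the slab is
\[
c(|I|)\,\Omega_\pm(\phi_s)\exp\Big(-\frac12\int_{I\times\R}gP''(a_\pm)\wick{\phi^2}\Big)\Omega_\pm(\phi_t).
\]
By the Markov property $c$ is an exponential, and its rate is the ground state energy used to define $E_\pm$. By {\bf (G1)}, polynomials of bounded degree are the same for equivalent Gaussian measures, with equivalent $L^2$ norms.

Define unitary maps $\mathcal U_\pm:L^2(\mu_\pm)\to L^2(\mu)$ by $\mathcal U_\pm h=\Theta_{a_\pm/\ve}^*(\Omega_\pm h)$. Then $\psi_\pm=\mathcal U_\pm1$ is the ground state of
\[
H_\pm:=\mathcal U_\pm\big(E_\pm+\mathrm d\Gamma(A_\pm^{1/2})\big)\mathcal U_\pm^*.
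\]
Apply \eqref{shift} with $w=a_\pm/\ve$. The terms of order $\ve^{-2}$ and $\ve^{-1}$ cancel because $a_\pm$ is a critical zero of $U$, and we obtain
\begin{equation}\label{well}
\langle\mathcal U_\pm h,T_I(Fe^{-V_I})\,\mathcal U_\pm h'\rangle
=e^{-|I|E_\pm}\,\E_\pm\big[h(\phi_s)\,F(\phi+a_\pm/\ve)\,e^{-W_\pm}\,h'(\phi_t)\big],
\end{equation}
where
\[
W_\pm=W_\pm'+\beta\ve\int_{I\times\R}g\phi,\qquad W_\pm'=\sum_{k\ge3}\frac{\ve^{k-2}}{k!}\int_{I\times\R}gP^{(k)}(a_\pm)\wick{\phi^k}.
\]

\subsection{Splitting the semigroup between the wells}

Fix $\gamma'\in(\En/2,\gamma)$, and then $\ell\ge1$ so large that
\[
\vartheta:=e^{-2\gamma\ell}\quad\text{and}\quad\theta:=e^{-2\gamma'\ell}\quad\text{satisfy}\quad10\vartheta\le\theta.
\]
We cut time into blocks $I_j=[j\ell,(j+1)\ell]$, and from now on $W_\pm$ refers to $I_0$. Consider the observables
\[
Y^\pm(w)=\Big(\int_{I_0\times\R}e^{-x^2}(w-a_\pm)^2,\ \sum_{k\ge3}\frac1{k!}\int_{I_0\times\R}gP^{(k)}(a_\pm)(w-a_\pm)^k\Big).
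\]
For $\delta\in(0,1)$, let $\G^\pm=\{|Y^\pm_\ve|\le\delta\}$ and $\tilde\G^\pm=\{\phi:\phi+a_\pm/\ve\in\G^\pm\}$.

\begin{lemma}\label{cutoff}
Given $r<\infty$, the following hold for all sufficiently small $\delta$.
\begin{enumerate}
\item $\E_\pm[\one_{\tilde\G^\pm}e^{2r|W_\pm|}]\le C$ and $1-\PP_\pm(\tilde\G^\pm)\le e^{-c/\ve^2}$. Moreover $\one_{\tilde\G^\pm}e^{-W_\pm}\to1$ in $L^r(\PP_\pm)$.
\item $|Y^\pm(a_\mp)|>\delta$, and every path with both limits $a_+$ and $|Y^-(w)|\le\delta$ has $\Act(w)>3S/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\tilde\G^\pm$ we have $|W_\pm'|\le\delta\ve^{-2}$. For $s\le\delta\ve^{-2}$, {\bf (G1)} gives
\[
\PP_\pm(|W_\pm'|>s)\le C\sum_{3\le k\le\deg P}\exp\big(-cs(s\ve^2)^{2/k-1}\big)\le C\exp(-cs\delta^{-1/3}),
\]
with $c$ independent of $\delta$. This gives the first bound, since $W_\pm-W'_\pm$ is Gaussian. The second bound is also {\bf (G1)}. The convergence follows because $W_\pm\to0$ in probability.

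If the last assertion of (2) failed for a sequence $\delta\to0$, we would have paths of action at most $3S/2$ converging weakly to $a_-$ on $I_0$. This contradicts Lemma \ref{return}.
\end{proof}

We fix $r$ large enough, depending only on $\ell$ and $\gamma_\pm$, for the finitely many uses of H\"older's inequality below. Then we fix $\delta$. Let $\Egs$ be the bottom of the spectrum of $H_\ve$, and set
\[
H=H_\ve-\Egs,\qquad\sT=e^{-\ell H},\qquad \sT_-=e^{\ell\Egs}T_{I_0}(\one_{\G^-}e^{-V_{I_0}}),\qquad\sT_+=\sT-\sT_-.
\]
The operators $\sT_\pm$ are positivity preserving contractions. They are self-adjoint, since $\G^-$ is invariant under the reflection of $I_0$.

\begin{prop}\label{harmonic}
For every continuous function $\varphi$ vanishing at infinity,
\begin{equation}\label{calculus}
\|\varphi(H_\ve)-\varphi(H_+)-\varphi(H_-)\|\to0.
\end{equation}
Moreover:
\begin{enumerate}
\item $\Egs\to E_-$, there is a unit vector $\Omega\ge0$ with $H\Omega=0$ and $\Omega=\psi_-+o(1)$, and $H\ge\gamma/2$ on $\Omega^\perp$;
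\item $\lambda:=\|\sT_+\|=e^{-\ell\nu}$ with $\nu\to\En$, and there is a unit vector $\psi\ge0$ with $\sT_+\psi=\lambda\psi$ and $\psi=\psi_++o(1)$;
\item $\|\sT_+\sT_-\|+\|\sT_+\Omega\|+\|\sT_-\psi\|\le e^{-c_0/\ve^2}$ for some $c_0>0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{well}, Lemma \ref{cutoff} and \eqref{sandwich} for $\PP_\pm$, we have $T_{I_0}(\one_{\G^\pm}e^{-V_{I_0}})=e^{-\ell H_\pm}+o(1)$ in norm. By Proposition \ref{LD}, the event that both or neither of $\G^\pm$ occur has an exponentially small contribution. So does the event that $\G^-$ holds on only one of two consecutive blocks.

Hence $e^{-\ell\Egs}\sT_\pm=e^{-\ell H_\pm}+o(1)$, and the product of these two operators is exponentially small. This proves \eqref{calculus} for polynomials in $e^{-\ell x}$ without constant term. The general case follows by uniform approximation, the spectra being uniformly bounded from below.

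Assertions (1) and (2) follow, since $H_\pm$ has the simple ground state $\psi_\pm$ and the gap $\gamma_\pm$. The eigenvectors can be taken nonnegative because the operators preserve positivity. To finish (3), use $(1-\sT_+)\sT_+\Omega=\sT_+\sT_-\Omega$ and $\lambda\sT_-\psi=\sT_-\sT_+\psi$.
\end{proof}

\begin{remark}
The proof of \eqref{calculus} does not use {\bf (A3)}. If $0<\En<m$ and $\En$ is not one of the finitely many eigenvalues of $\mathrm d\Gamma(A^{1/2})$ below $m$, it shows that $H_\ve$ has an eigenvector $\psi_++o(1)$. The false vacuum is then stable for all times.
\end{remark}

\section{First passage from the false vacuum to the true one}\label{secPassage}

Let $Y^j$ and $\G_j$ be the translates of $Y^-$ and $\G^-$ to $I_j$, and let $J_n=[-n\ell,(n+1)\ell]$. For $F$ depending on the field during $J_n$, define
\[
\Q[F]=\lambda^{-n}e^{|J_n|\Egs}\big\langle\psi,T_{J_n}\big(F\,\one_{\G_{-n}^c}\cdots\one_{\G_{-1}^c}\one_{\G_0}\,e^{-V_{J_n}}\big)\Omega\big\rangle.
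\]
This does not depend on $n$, because $\sT_+\psi=\lambda\psi$ and $\sT\Omega=\Omega$. It is a positive measure on each $J_n$, describing paths which first reach the lower well during $I_0$. Its mass is
\[
\alpha:=\langle\Omega,\rho\rangle=(1-\lambda)\langle\Omega,\psi\rangle,\qquad\text{where }\rho:=\sT_-\psi=(\sT-\lambda)\psi.
\]

\subsection{Concentration on the geodesic}

Let $\mathcal P$ be the set of paths with $|Y^0(w)|\le\delta$ and $|Y^j(w)|\ge\delta$ for all $j<0$. A path of finite action in $\mathcal P$ tends to $a_+$ at $-\infty$. By Lemma \ref{cutoff}(2),
\begin{equation}\label{dichotomy}
\text{every $w\in\mathcal P$ with $\Act(w)\le3S/2$ is a connection.}
\end{equation}
Thus $\Act\ge S$ on $\mathcal P$, with equality only at translates $u_\tau$. The conditions on $Y^0$ and $Y^{-1}$ confine such $\tau$ to a bounded interval.

\begin{lemma}\label{concentration}
We have $\ve^2\log\alpha\to-S$, and for every $c>0$ there is $n$ such that $\|\sT^n\rho\|\le\alpha e^{c/\ve^2}$ for small $\ve$. Moreover, there are uniformly bounded random variables $\tau_\ve$ such that, for every scalar observable $Y$,
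\begin{equation}\label{conc}
\Q\big[|Y_\ve-Y(u_{\tau_\ve})|\big]=o(\alpha).
\end{equation}
\end{lemma}

\begin{proof}
\textsc{$\bullet$ Step 1: lower bound.} Cut $u$ at times where it is $H^1$-close to the wells, and add two segments. This gives a bounded path $w$ from $a_+$ to $a_-$, on some $I=[0,t]$, with action arbitrarily close to $S$. By \eqref{shift} with $w/\ve$,
\[
\langle\psi,\Omega\rangle=\langle\psi,e^{-tH}\Omega\rangle=e^{t\Egs-\Act_I(w)/\ve^2}\,\E\big[(\Theta_{a_+/\ve}\psi)(\phi_0)\,e^{-Z_\ve/\ve}\,(\Theta_{a_-/\ve}\Omega)(\phi_t)\big],
\]
where $Z_\ve$ is bounded in $L^2(\PP)$. The two outer factors are nonnegative and converge in $L^2$ to the strictly positive functions $\Omega_\pm$. So with probability at least $1/2$ the integrand exceeds $ce^{-C/\ve}$. Hence $\liminf\ve^2\log\alpha\ge-S$.

\step{Step 2: upper bound.} We have $\alpha\le\|\sT^n\rho\|\le\lambda^{-n}\|\sT_+^n\sT_-\sT^n\|$. Proposition \ref{LD} on $J_n$ gives $\limsup\ve^2\log\|\sT^n\rho\|\le-S_n$, where $S_n\uparrow\inf_{\mathcal P}\Act\ge S$ by \eqref{exhaust}. This proves the first two assertions.

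\step{Step 3: concentration.} Recall that $\tau\mapsto X(u_\tau)$ is continuous and strictly increasing. Choose a bounded continuous function $\hat\tau$ with $\hat\tau(X(u_\tau))=\tau$ whenever $u_\tau\in\mathcal P$, and set $\tau_\ve=\hat\tau(X_\ve)$. For $s>0$, the closed condition $|Y(w)-Y(u_{\hat\tau(X(w))})|\ge s$ excludes every element of $\mathcal P$ of action $S$. By \eqref{exhaust} and Proposition \ref{LD} on a large $J_n$, the corresponding event contributes at most $e^{-(S+c)/\ve^2}$ to \eqref{conc}. Its complement contributes at most $s\alpha$.
\end{proof}

\subsection{Relaxation in the lower well}

So far we only know the ratio $\|\sT^n\rho\|/\alpha$ up to a factor $e^{c/\ve^2}$. We now show that it becomes bounded after the time $\gamma'^{-1}\log(1/\ve)$. A spectral gap alone would require a time of order $\ve^{-2}$.

\begin{lemma}\label{harnack}
There is $c_1>0$ such that every unit vector $\zeta\ge0$ satisfies
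\[
\|\sT_-\zeta\|\le C\big(\langle\Omega,\zeta\rangle+e^{-c_1/\ve^2}\big)^{1-\theta}.
\]
\end{lemma}

\begin{proof}
Write $\zeta=\mathcal U_-h$. In this proof $L^p$ norms refer to $\mu_-$. We have $\|h\|_2=1$, and we set $x=\|h\|_1\le1$.

\step{Step 1: upper bound in terms of $x$.} Let $r'$ be conjugate to $r$, and let $q=1+2\vartheta$. Since $r$ is large, $(2/r'-1)(q/r'-1)\ge\vartheta$. By \eqref{well}, Lemma \ref{cutoff} and {\bf (G2)},
\[
|\langle\mathcal U_-h',\sT_-\zeta\rangle|\le C\,\E_-\big[|h'(\phi_0)h(\phi_\ell)|^{r'}\big]^{1/r'}\le C\|h'\|_2\|h\|_q.
\]
Interpolation gives $\|h\|_q\le x^{2/q-1}$, so $\|\sT_-\zeta\|\le Cx^{1-4\vartheta}$.

\step{Step 2: upper bound on $x$.} Since $\mathcal U_-^*\Omega\to1$, the set $B=\{\mathcal U_-^*\Omega\ge1/2\}$ has measure at least $1/2$. Put $Z=\one_B(\phi_0)h(\phi_\ell)$ and $p=1-2\vartheta$. The reverse inequality in {\bf (G2)} gives $\E_-Z\ge\|\one_B\|_{1/2}\|h\|_p$, and H\"older's inequality gives $x\le\|h\|_p^{p/(2-p)}$. Hence $x\le C(\E_-Z)^{1-4\vartheta}$. Finally,
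\begin{align*}
\E_-Z&\le\E_-\big[Z\one_{\tilde\G^-}e^{-W_-}\big]^{1-\vartheta}\,\E_-\big[Z\one_{\tilde\G^-}e^{|W_-|/\vartheta}\big]^{\vartheta}+\big(1-\PP_-(\tilde\G^-)\big)^{1/2}\\
&\le C\langle\Omega,\sT_-\zeta\rangle^{1-\vartheta}+e^{-c_1/\ve^2},
\end{align*}
and $\langle\Omega,\sT_-\zeta\rangle\le\langle\Omega,\sT\zeta\rangle=\langle\Omega,\zeta\rangle$. We conclude because $(1-4\vartheta)^2(1-\vartheta)\ge1-\theta$.
\end{proof}

\begin{lemma}\label{relax}
For all $t\ge0$, we have $\|e^{-tH}\rho\|\le\alpha\exp\big(C+C\ve^{-2}e^{-2\gamma't}\big)$.
\end{lemma}

\begin{proof}
The vectors $\rho_n=\sT^n\rho$ are nonnegative, have nonincreasing norms, and satisfy $\langle\Omega,\rho_n\rangle=\alpha$. Fix $n_0$ with $\|\rho_{n_0}\|\le\alpha e^{\min(c_0,c_1)/2\ve^2}$. For $n>n_0$,
\[
\sT_+\rho_n=\sT_+^{n-n_0+1}\rho_{n_0}+\sum_{j=n_0}^{n-1}\sT_+^{n-j}\sT_-\rho_j.
\]
By Proposition \ref{harmonic}, the sum has norm at most $(1-\lambda)^{-1}e^{-c_0/\ve^2}\|\rho_{n_0}\|=o(\alpha)$.

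The first term is a contribution from paths which return to $a_+$. A path in $\mathcal P$ with $|Y^j(w)|\ge\delta$ for all $j>n_0$ has action greater than $3S/2$, by \eqref{dichotomy}. So by \eqref{exhaust} and Proposition \ref{LD}, this term has norm at most $e^{-5S/4\ve^2}$ for some fixed $n=n_1$, and hence for all $n\ge n_1$.

Thus $\|\sT_+\rho_n\|\le\alpha$ for $n\ge n_1$, and Lemma \ref{harnack} gives $\|\rho_{n+1}\|\le C\alpha^{1-\theta}\|\rho_n\|^\theta$. The numbers $x_n=\log(\|\rho_n\|/\alpha)$ are all at most $C\ve^{-2}$, and satisfy $x_{n+1}\le\theta x_n+C$ for $n\ge n_1$. Therefore $x_n\le C+C\ve^{-2}\theta^n$. Intermediate times follow by monotonicity.
\end{proof}

Let $\eta=\phi-a_-/\ve$. For $f\in L^2(\R)$ and $1\le k\le\deg P$, put $O_k(f)=\int f\,\wick{\eta^k}\d x$, the Wick power being expanded by the binomial formula. If $O$ is a function on $\mu$-space, we write $O^t=O(\phi_t)$.

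\begin{lemma}\label{moments}
Let $O=O_k(f)$ with $\|f\|=1$. For all $p\ge1$ and $t\in\R$,
\begin{equation}\label{mom}
\big\||O|^p\Omega\big\|^{1/p}\le Cp^{k/2},\qquad \Q\big[\ve^k|O^t|\big]\le C\alpha\min\big(1,\ve+e^{-\gamma't}\big)^k.
\end{equation}
\end{lemma}

\begin{proof}
All positive integer powers of the kernel of $\omega^{-1}$ are integrable, so $\int f\,\wick{\phi^k}$ has $L^2(\mu)$ norm at most $C\|f\|$. By {\bf (G1)}, \eqref{sandwich} and Proposition \ref{LD},
\begin{equation}\label{crude}
N_{I_0}\big(|O^t|^pe^{-V_{I_0}}\big)\le e^{C/\ve^2}\big(C(p+\ve^{-2})\big)^{kp/2}\qquad(t\in I_0,\ p\ge1).
\end{equation}

Write $\Omega=\sT_-\Omega+\sT_+\Omega$. By \eqref{well}, \eqref{sandwich} for $\PP_-$, Lemma \ref{cutoff} and {\bf (G1)}, we have $\||O|^p\sT_-\Omega\|\le(Cp)^{kp/2}$. For a large fixed $M$, Proposition \ref{harmonic}(3) and \eqref{crude} give
\[
\big\||O|^p\sT_+\Omega\big\|\le\big\||O|^{Mp}\sT_+\Omega\big\|^{1/M}\|\sT_+\Omega\|^{1-1/M}\le e^{-c/\ve^2}\big(C(p+\ve^{-2})\big)^{kp/2}\le(Cp)^{kp/2}.
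\]
This proves the first bound.

For the second, we use $\Q|O^t|\le\alpha\,(\alpha^{-1}\Q|O^t|^p)^{1/p}$. If $t\ge\ell$, then $\Q|O^t|^p=\langle e^{-(t-\ell)H}\rho,|O|^p\Omega\rangle$. We take $p=1+\ve^{-2}e^{-2\gamma't}$ and apply Lemma \ref{relax} and the first bound. If $t<\ell$, we take $p=\ve^{-2}$ and factor $\Q|O^t|^p$ into blocks. The block containing $t$ is bounded by \eqref{crude}. The others give $\lambda^{-1}\sT_+$, $\sT_-$ or $\sT$, which are contractions, and $\alpha^{-\ve^2}$ is bounded.
\end{proof}

\subsection{An approximate eigenvector}

Let $\Pi$ be the orthogonal projection onto $\Omega^\perp$. Define operators from $L^2(\R)$ to $\Omega^\perp$ by
\[
\sF f=\Pi\,\eta(f)\Omega,\qquad\sR f=\Pi\,R(f)\Omega,\qquad\text{where }R(f)=\sum_{k\ge2}\frac{\ve^{k-1}}{k!}O_k\big(gP^{(k+1)}(a_-)f\big).
\]
Thus $\ve R(f)$ is the Wick ordered version of $\langle f,\mathsf n(\ve\phi)\rangle$. By \eqref{mom},
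\[
\|\sF\|\le C,\qquad\|\sR\|\le C\ve,\qquad\sR=\sR\one_\Lambda.
\]
Set $T=\gamma'^{-1}\log(1/\ve)$ and $\varrho=\alpha e^{\nu T}$. Since $\gamma'<\En<2\gamma'$,
\begin{equation}\label{scales}
\ve\varrho=o(\alpha/\ve),\qquad\alpha/\ve\le\varrho,\qquad\varrho\to0.
\end{equation}

\begin{prop}\label{quasi}
There is $\Psi\in\Omega^\perp\cap D(H^2)$ such that $\Psi=\psi_++o(1)$ and
\[
\|(H^2-\nu^2)\Psi\|+\|\sF^*\Psi\|\le C\varrho.
\]
Moreover, $\kappa_\ve^{-1}\sR^*\Psi\to b_\En$ weakly in $L^2$, for some numbers $\kappa_\ve$ with $c\alpha/\ve\le\kappa_\ve\le C\alpha/\ve$.
\end{prop}

\begin{proof}
\textsc{$\bullet$ Step 1: construction.} For $s\ge0$, let $\Psi_s=\ell^{-1}\int_s^{s+\ell}e^{-t(H-\nu)}\psi\d t$, and take $\Psi=\Pi\Psi_T$. We have
\begin{equation}\label{deriv}
\frac{\mathrm d}{\mathrm ds}\Psi_s=-(H-\nu)\Psi_s=\ell^{-1}e^{\nu(s+\ell)}e^{-sH}\rho.
\end{equation}
Since $(\sT-\lambda)\psi=\rho$ is exponentially small, $\Psi_0=\psi+o(1)$ and $\Psi_T=\Psi_0+o(1)$. Also $\langle\Omega,\psi\rangle\to0$, so $\Psi=\psi_++o(1)$. The operator $(H+\nu)e^{-H}$ is bounded, and $\|e^{-(T-1)H}\rho\|\le C\alpha$ by Lemma \ref{relax}. Hence \eqref{deriv} gives $\|(H^2-\nu^2)\Psi\|\le C\varrho$.

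\step{Step 2: matrix elements.} We claim that, for $O=1$ or $O=O_k(f)$,
\begin{equation}\label{represent}
\langle\Psi_T,O\Omega\rangle=\frac1\ell\int_{-\infty}^{T+\ell}e^{\nu t}\,\Q[O^t]\d t.
\end{equation}
By \eqref{deriv}, the integral over $[\ell,T+\ell]$ accounts for $\Psi_T-\Psi_0$. For $t\in I_0$, write $\langle\psi,e^{-tH}O\Omega\rangle$ as a path integral over $[0,n\ell]$, and split it according to the first $j$ for which $\G_j$ occurs. The term with no such $j$ tends to $0$ as $n\to\infty$, because $\|\sT_+\|<1$. After translating each term by $-j\ell$, we get
\[
\langle\psi,e^{-tH}O\Omega\rangle=\sum_{j\ge0}\lambda^j\,\Q[O^{t-j\ell}].
\]
Multiplying by $\ell^{-1}e^{\nu t}$ and integrating over $I_0$ gives the rest of \eqref{represent}.

For $t\le T+\ell$ we have $\ve\le Ce^{-\gamma't}$. So \eqref{represent} and \eqref{mom} give $|\langle\Psi_T,\Omega\rangle|\le C\varrho$ and
\[
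|\langle\Psi_T,\eta(f)\Omega\rangle|\le C\alpha\ve^{-1}e^{(\nu-\gamma')T}\|f\|=C\varrho\|f\|.
\]
This proves the bound on $\sF^*\Psi$.

\step{Step 3: the limit of $\sR^*\Psi$.} Similarly,
\[
\langle\Psi,\sR f\rangle=\frac1{\ell\ve}\int_{-\infty}^{T+\ell}e^{\nu t}\,\Q[\ve R(f)^t]\d t+O(\ve\varrho\|f\|).
\]
Only powers $k\ge2$ occur in $R(f)$, so the integrand is at most $C\alpha\,e^{\nu t}\min(1,e^{-2\gamma't})\|f\|$ in absolute value. Hence $\|\sR^*\Psi\|\le C\alpha/\ve$, and the times $|t|>t_0$ contribute at most $Ce^{-ct_0}\|f\|\alpha/\ve$.

It remains to identify the limit for bounded $f$. On $[-t_0,t_0]$ we can replace $\nu$ by $\En$, with an error $o(\alpha/\ve)$. We then apply \eqref{conc} to
\[
Y(w)=\int_{-t_0}^{t_0}e^{\En t}\langle f,\mathsf n(w(t))\rangle\d t.
\]
As $t_0\to\infty$, $Y(u_\tau)$ tends to $e^{\En\tau}\langle f,b_\En\rangle$, uniformly for bounded $\tau$. The conclusion follows with $\kappa_\ve=(\ell\ve)^{-1}\Q[e^{\En\tau_\ve}]$.
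\end{proof}

\section{Decay in real time}\label{secDecay}

We now work in $\Omega^\perp$, complexified when necessary, where $H\ge\gamma/2$. The next lemma expresses the field equation and the canonical commutation relations.

\begin{lemma}\label{field}
For $f\in H^2(\R)$, we have $\sF f\in D(H^2)$ and $H^2\sF f=\sF Af+\sR f$. Moreover, $\sJ:=\sqrt2H^{1/2}\sF$ is an isometry on $L^2(\R)$.
\end{lemma}

\begin{proof}
By density we may take $f\in C_c^\infty(\R)$. Let $w=\varphi(t)f(x)$, with $\varphi$ smooth and supported in the interior of $I=[0,t_1]$. Apply \eqref{shift} to $Fe^{-V_I}$ with the shift $sw$, and differentiate at $s=0$. This is legitimate because $e^{-V_I(\cdot+sw)}$ is bounded in every $L^p$ for $|s|\le1$, at fixed $\ve$. For $F$ affine in the field, we obtain
\[
T_I\big(e^{-V_I}\partial_wF\big)=T_I\Big(e^{-V_I}F\int\big(-\varphi''(t)\,\phi_t(f)+\varphi(t)\,L^t\big)\d t\Big),
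\]
where $L=\eta(Af)+R(f)+\beta\ve\int gf$.

Take $F=1$ and apply this to $\Omega$. We get $H^2e^{-tH}\phi(f)\Omega=e^{-tH}L\Omega$ for $t>0$. Applying $\Pi$ and letting $t\to0$ gives the first assertion.

Next take $F=\phi_{t_0}(f)$, and evaluate in the state $\Omega$. The function $k(t)=\langle\phi(f)\Omega,e^{-|t-t_0|H}\phi(f)\Omega\rangle$ satisfies $-k''=\|f\|^2\delta_{t_0}$ up to a continuous function. Comparing the jumps of $k'$ at $t_0$ gives $2\langle\sF f,H\sF f\rangle=\|f\|^2$.
\end{proof}

Set $\sB=\sqrt2\,\sR^*H^{1/2}$. It maps $D(H)$ to $L^2(\Lambda)$, with $\|\sB\zeta\|\le C\ve\|H\zeta\|$. By Lemma \ref{field}, for $f\in H^2$ and $\zeta\in D(H)$,
\begin{equation}\label{block}
\langle H\sJ f,H\zeta\rangle=\langle Af,\sJ^*\zeta\rangle+\langle f,\sB\zeta\rangle.
\end{equation}
Taking $\zeta=\sJ f$ shows that $\sJ:H^1\to D(H)$ is bounded, uniformly in $\ve$. Then \eqref{block} shows that $\sJ^*:D(H)\to H^1$ is bounded, and the identity extends to $f\in H^1$. It also shows that $\sB\sJ$ is symmetric on $H^1$. Since the range of $\sB$ lies in $L^2(\Lambda)$, we deduce
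\[
\sB\sJ=\one_\Lambda\,\sB\sJ\,\chi.
\]

The orthogonal projection $1-\sJ\sJ^*$ onto $\mathcal M:=\ker\sJ^*$ preserves $D(H)$. So the restriction of the form $\|H\zeta\|^2$ to $\mathcal M$ is closed and densely defined. Let $\sD$ be the associated self-adjoint operator. Fix numbers
\[
\En<E_1<E_2<\min(2\gamma,\En+\gamma_+).
\]

\begin{lemma}\label{onelevel}
The spectral subspace of $\sD$ for $[0,E_1^2]$ has dimension at most one.
\end{lemma}

\begin{proof}
Otherwise, along a sequence $\ve\to0$, there are unit vectors $\zeta\in\mathcal M$ with $\|H\zeta\|\le E_1$ and $\zeta\perp\psi_+$. Since $\zeta\perp\Omega$, we also have $\langle\zeta,\psi_-\rangle\to0$.

Lemma \ref{field} gives $H^{-2}\sF=\sF A^{-1}+O(\ve)$. Polynomial approximation then gives $H^{-1/2}\sF=\sF A^{-1/4}+o(1)$ in norm. Using $\sJ^*\zeta=0$, we get
\[
\langle\zeta,\sF f\rangle=\langle H^{1/2}\zeta,\sF A^{-1/4}f\rangle+o(1)\|f\|=o(1)\|f\|.
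\]
By \eqref{mom}, $\|\eta(f)(\Omega-\psi_-)\|^2\le\|\eta(f)^2(\Omega-\psi_-)\|\,\|\Omega-\psi_-\|=o(1)\|f\|^2$. Therefore $\langle\zeta,\eta(f)\psi_-\rangle=o(1)\|f\|$.

Below $\min(2\gamma,\En+\gamma_+)$, the spectral subspace of $H_+-E_-$ is spanned by $\psi_+$. That of $H_--E_-$ lies in the span of $\psi_-$ and of the one-particle vectors $\eta(f)\psi_-$ with $f$ in the spectral subspace $\{A\le4\gamma^2\}$. For such $f$ we have $\|\eta(f)\psi_-\|\ge c\|f\|$. So the projections of $\zeta$ on both subspaces tend to $0$. By \eqref{calculus}, $\one_{[0,E_2]}(H)\zeta\to0$, which contradicts $\|H\zeta\|\le E_1$.
\end{proof}

\begin{lemma}\label{coupling}
The operator $\sD$ has a real unit eigenvector $\xi=\psi_++o(1)$, with eigenvalue $\nu_*^2$, where $\nu_*\to\En$. Moreover, if $b:=\sB\xi$ and $\kappa:=\sqrt{2\En}\,\kappa_\ve$, then $b/\kappa\to b_\En$ weakly in $L^2(\Lambda)$.
\end{lemma}

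\begin{proof}
Write the vector of Proposition \ref{quasi} as $\Psi=\sJ f+\Psi'$, with $\Psi'\in\mathcal M$. By the spectral theorem, $H^{1/2}\Psi=\nu^{1/2}\Psi+O(\varrho)$. Hence
\begin{equation}\label{BPsi}
f=\sqrt2\,\sF^*H^{1/2}\Psi=O(\varrho),\qquad\sB\Psi=\sqrt{2\nu}\,\sR^*\Psi+O(\ve\varrho)=O(\varrho).
\end{equation}
Now \eqref{block} with $\zeta=\Psi$ gives $\langle Af,f\rangle=O(\varrho^2)$, that is, $\|f\|_{H^1}=O(\varrho)$.

For $\zeta\in\mathcal M\cap D(H)$, the same identity gives
\[
\langle H\Psi',H\zeta\rangle-\nu^2\langle\Psi',\zeta\rangle=\langle(H^2-\nu^2)\Psi,\zeta\rangle-\langle f,\sB\zeta\rangle=O(\varrho)\|H\zeta\|.
\]
So the component $\xi'$ of $\Psi'$ in the spectral subspace $\{\sD>E_1^2\}$ satisfies $\|H\xi'\|=O(\varrho)$. Since $\|\Psi'\|\to1$, the subspace in Lemma \ref{onelevel} is nontrivial. Thus $\Psi'=c_\ve\xi+\xi'$, where $\xi$ is an eigenvector, $c_\ve\to1$ and $\nu_*=\nu+O(\varrho)$. Finally,
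\[
c_\ve b=\sB\Psi-\sB\sJ f-\sB\xi'=\sB\Psi+O(\ve\varrho).
\]
We conclude by \eqref{BPsi}, \eqref{scales} and Proposition \ref{quasi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textsc{$\bullet$ Step 1: the resolvent.} Let $\sD'\ge E_1^2$ be the restriction of $\sD$ to the orthogonal complement $\mathcal M'$ of $\xi$ in $\mathcal M$. For $z$ in a small fixed disc around $\En^2$, define
\[
\Sigma(z)=\sB\sJ-\sB(\sD'-z)^{-1}\sB^*,
\]
where $\sB^*f$ is regarded as a functional on the form domain of $\sD'$. This family is analytic, has norm $O(\ve)$ from $H^1$ to $L^2$, and satisfies $\Sigma=\one_\Lambda\Sigma\chi$.

Let $\im z>0$, and write $(H^2-z)^{-1}\xi=q\xi+\sJ f+\xi'$, with $q\in\mathbb C$ and $\xi'\in\mathcal M'$. Test the resolvent equation against $\mathcal M'$, the range of $\sJ$, and $\xi$. By \eqref{block} we obtain, in this order,
\begin{equation}\label{system}
\xi'=-(\sD'-z)^{-1}\sB^*f,\qquad(A-z+\Sigma(z))f=-qb,\qquad(\nu_*^2-z)q+\langle b,f\rangle=1.
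\end{equation}
The second equation gives $\chi f=-q(1+G\Sigma)^{-1}Gb$. Therefore
\begin{equation}\label{resolvent}
\langle\xi,(H^2-z)^{-1}\xi\rangle=\frac1{\nu_*^2-z-s(z)},\qquad s(z)=\big\langle b,(1+G(z)\Sigma(z))^{-1}G(z)b\big\rangle.
\end{equation}
The function $s$ is continuous up to the real axis. The operators $G(z)$ are compact on $L^2$ and norm continuous in $z$. So Lemma \ref{coupling} gives
\[
\kappa^{-2}s(z)\to\langle b_\En,G(z)b_\En\rangle\quad\text{uniformly on the closed upper half disc.}
\]
Let $s_0$ be the value of this limit at $z=\En^2$. Since $\En\notin\mathcal X$, we have $\im s_0=\sigma(\En)>0$. After shrinking the disc, $\im s>0$ on its real diameter for all small $\ve$.

\step{Step 2: the decay law.} By \eqref{resolvent}, the spectral measure of $H^2$ in the state $\xi$ has the density $\pi^{-1}\im(\nu_*^2-x-s(x))^{-1}$ on this diameter. Recall that $\kappa\to0$. Hence, on any bounded interval, the spectral measure of $2\nu_*\kappa^{-2}(H-\nu_*)$ in $\xi$ eventually has a density, which converges pointwise to
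\[
\frac1\pi\,\frac{\sigma(\En)}{(y+\re s_0)^2+\sigma(\En)^2}.
\]
This is a probability density. By Scheff\'e's lemma the measures converge in total variation, so their Fourier transforms converge uniformly on $\R$. Since $\xi=\psi_++o(1)$, we obtain the decay law with
\[
E_\ve=\Egs+\nu_*-\frac{\kappa^2\re s_0}{2\nu_*},\qquad\Gamma_\ve=\frac{\kappa^2\sigma(\En)}{\nu_*}.
\]
As $\kappa$ is comparable to $\alpha/\ve$, Lemma \ref{concentration} gives $\ve^2\log\Gamma_\ve\to-2S$.

\step{Step 3: absence of eigenvalues.} Suppose that $q\xi+\sJ f+\xi'$ lies in the kernel of $H^2-z$, with $z$ on the real diameter. Then \eqref{system} holds with $0$ in place of $1$. Outside $\Lambda$, the function $f\in L^2$ solves $-f''=(z-m^2)f$ with $z>m^2$, so it vanishes there. In particular it is outgoing, and again $\chi f=-q(1+G\Sigma)^{-1}Gb$. Thus $(\nu_*^2-z-s(z))q=0$. Since $\im s(z)>0$, we get $q=0$, then $f=0$ and $\xi'=0$.
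\end{proof}

\begin{remark}
Formula \eqref{resolvent} also holds for $\En\in\mathcal X$, with $s_0$ real. The Stieltjes transforms of the spectral measures of $\kappa^{-2}(H^2-\nu_*^2)$ then converge to that of a point mass. So, for every $c>0$, the false vacuum still survives up to the time $e^{(2S-c)/\hbar}$. Only the upper bound on the lifetime uses $\En\notin\mathcal X$.
\end{remark}

\appendix

\section{About the condition {\bf (A3)} and the set $\mathcal X$}\label{appA}

The interval in {\bf (A3)} is nonempty only if $\gamma>m/2$. We check that this happens for the usual double well, and that $\mathcal X$ can be empty.

\begin{corollary}\label{quartic}
Let $P(y)=\lambda_0(y^2-1)^2-c$, with $c$ chosen so that $\min U=0$. If $\lambda_0$ is large enough, depending on $m$ and $g$, then {\bf (A1--2)} hold with $a_\pm=\pm a$ and $\gamma=m$, and $\En=2\beta\int ga$. If moreover $|\Lambda|\le\pi/(\sqrt3m)$, the conclusions of Theorem \ref{main} hold for every $\En\in(m,2m)$.
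\end{corollary}

\begin{proof}
Compare a minimizer $v$ of $U$ with a fixed function equal to $1$ on $\Lambda$. This gives $\|v\|_{H^1}\le C$ and $\int g(v^2-1)^2\le C/\lambda_0$. By equicontinuity, $|v|>3/4$ on the support of $g$ for large $\lambda_0$. The function $|v|$ is also a minimizer, so it solves the Euler--Lagrange equation and cannot vanish. Thus $v$ has a constant sign.

Since $P''>0$ on $[3/4,\infty)$, the functional $U$ is strictly convex among functions which are at least $3/4$ on the support of $g$. So there is a single positive minimizer $a$, and $gP''(a)\ge0$. This gives $\gamma_\pm=m$, and the formula for $\En$ follows by symmetry.

Since $-a<u<a$, the function $\mathsf n(u)=4\lambda_0g(u+a)^2(u-2a)$ is negative where $g>0$, and so is $b_E$. For $E\in(m,2m)$, let $y$ solve $(A-E^2)y=0$ with $y=0$ and $y'=1$ at the left end of $\Lambda$. By Sturm's comparison theorem, $y$ stays positive over a distance at least $\pi/\sqrt{E^2-m^2}>|\Lambda|$. Hence $\int b_Ey<0$, and $E\notin\mathcal X$ by Lemma \ref{emission}.
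\end{proof}

\section{Large deviations in operator norm}\label{appB}

For a fixed Gaussian measure, large deviations of polynomials are classical \cite{Ledoux}. We need a bound which is uniform in the states placed at the two ends of the time interval.

\begin{proof}[Proof of Proposition \ref{LD}]
\textsc{$\bullet$ Step 1: Nelson's estimate.} Let $\deg P=2n$ and $v_\ve=\int_{I\times\R}g\,\wick{P(\ve\phi)}$. Let $v_{\ve,M}$ be its version with ultraviolet cutoff $M\ge2$. The standard estimates \cite[Chapter V]{SimonB} are
\[
v_{\ve,M}\ge-C(1+\ve^2\log M)^n,\qquad\|v_\ve-v_{\ve,M}\|_{L^2(\PP)}\le CM^{-c}.
\]
For $s\ge s_0$, choose $M$ so that the lower bound equals $1-s$. Then {\bf (G1)} gives
\[
\PP(v_\ve<-s)\le C\exp\big(-c\exp(cs^{1/n}\ve^{-2})\big).
\]
Integrating in $s$, we get $\|e^{-v_\ve/\ve^2}\|_p\le e^{C_p/\ve^2}$. The argument is locally uniform under bounded shifts of the field. The factor containing $\beta$ is bounded in every $L^p$, so the first assertion follows.

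\step{Step 2: finite dimensional approximation.} The kernel of $(-\Delta+m^2)^{-1}$ has integrable powers. Hence each form $\int c_kw_1\cdots w_k$ is Hilbert--Schmidt on $H^1(\R^2)$, and therefore on $H^1(I\times\R)$. Let $(e_i)$ be an orthonormal basis for $(\cdot,\cdot)_I$, and put $\pi_jw=\sum_{i\le j}(w,e_i)_Ie_i$. The compressions of these forms by $\pi_j$ converge in Hilbert--Schmidt norm.

This proves the weak continuity of $Y$, so the sets $\mathcal K_s=Y(\{\frac12\|w\|_I^2\le s\})$ are compact. Since the variance of $(\phi,w)_I$ is at most $\|w\|_I^2$, it also shows that $\int c_k\wick{(\pi_j\phi)^k}$ tends to $\int c_k\wick{\phi^k}$ in $L^2(\PP)$. For fixed $j$, removing the Wick ordering changes the first integral by a polynomial of degree at most $k-2$. By {\bf (G1)} and \eqref{sandwich}, given $d,L>0$ there is thus $j$ such that, for small $\ve$,
\[
N_I\big(\one\{|Y_\ve-Y(\ve\pi_j\phi)|>d\}\big)\le e^{-L/\ve^2}.
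\]

By \eqref{shift}, $N_I(e^{(\phi,w)_I})=e^{\|w\|_I^2/2}$. So the half space $\{\ve(\phi,w)_I\ge R\}$, with $\|w\|_I=1$, has norm at most $e^{-R^2/2\ve^2}$. If $R^2<2s$, finitely many such half spaces cover $\{\frac12\|\ve\pi_j\phi\|_I^2>s\}$. Consequently, for all $s\ge0$ and $d>0$,
\begin{equation}\label{FW}
\limsup_{\ve\to0}\ \ve^2\log N_I\big(\one\{\operatorname{dist}(Y_\ve,\mathcal K_s)>d\}\big)\le-s.
\end{equation}

\step{Step 3: Varadhan's argument.} Let $\Phi$ be lower semicontinuous and bounded from below, and let $L<\inf_w(\frac12\|w\|_I^2+\Phi(Y(w)))$. Fix $h>0$ and an integer $i_0$ with $i_0h+\inf\Phi>L$. By compactness, there is $d>0$ such that $\Phi>L-ih$ on the $d$-neighbourhood of $\mathcal K_{ih}$, for $0\le i\le i_0$. Split according to the first of these neighbourhoods which contains $Y_\ve$, if any. Then \eqref{FW} gives
\[
\limsup_{\ve\to0}\ \ve^2\log N_I\big(e^{-\Phi(Y_\ve)/\ve^2}\big)\le-L+h.
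\]

Apply this to the observable $(\int gP(w),Y(w))$, with $\Phi(v,y)=\max(v,-M)$ for $y\in\mathcal C$ and $\Phi=+\infty$ otherwise. On $\{v_\ve<-M\}$ we have $e^{-v_\ve/\ve^2}\le e^{-M/\ve^2}e^{-2v_\ve/\ve^2}$. By Step 1 this has norm at most $e^{(C-M)/\ve^2}$. Letting $M\to\infty$ proves the result when $Z_\ve=1$ and $\beta=0$.

Finally, absorb the factor containing $\beta$ into $Z_\ve$. With $F=\one_{\{Y_\ve\in\mathcal C\}}e^{-v_\ve/\ve^2}$, H\"older's inequality and Step 1 give
\[
N_I(Z_\ve F)\le N_I(F)^{1-1/p}N_I(|Z_\ve|^pF)^{1/p}\le C_p\,e^{C/p\ve^2}N_I(F)^{1-1/p},
\]
where $C$ does not depend on $p$. We let $\ve\to0$, and then $p\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aida} S. Aida, Tunneling for spatially cut-off $P(\phi)_2$-Hamiltonians, \emph{J. Funct. Anal.} 263 (2012); arXiv:1104.0486.
\bibitem{BFS} V. Bach, J. Fr\"ohlich, I. M. Sigal, Quantum electrodynamics of confined nonrelativistic particles, \emph{Adv. Math.} 137 (1998).
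\bibitem{Bog} V. I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem{Borell} C. Borell, Positivity improving operators and hypercontractivity, \emph{Math. Z.} 180 (1982).
\bibitem{CC} C. G. Callan, S. Coleman, Fate of the false vacuum. II. First quantum corrections, \emph{Phys. Rev. D} 16 (1977).
\bibitem{Coleman} S. Coleman, Fate of the false vacuum: semiclassical theory, \emph{Phys. Rev. D} 15 (1977).
\bibitem{CDKS} J.-M. Combes, P. Duclos, M. Klein, R. Seiler, The shape resonance, \emph{Comm. Math. Phys.} 110 (1987).
\bibitem{GRS} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, \emph{Ann. of Math.} 101 (1975).
\bibitem{HS} B. Helffer, J. Sj\"ostrand, R\'esonances en limite semi-classique, \emph{M\'em. Soc. Math. France} 24--25 (1986).
\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge Univ. Press, 1997.
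\bibitem{KOV} I. Yu. Kobzarev, L. B. Okun, M. B. Voloshin, Bubbles in metastable vacuum, \emph{Sov. J. Nucl. Phys.} 20 (1975).
\bibitem{Ledoux} M. Ledoux, A note on large deviations for Wiener chaos, \emph{S\'eminaire de Probabilit\'es XXIV}, Springer, 1990.
\bibitem{Leggett} A. J. Leggett, S. Chakravarty, A. T. Dorsey, M. P. A. Fisher, A. Garg, W. Zwerger, Dynamics of the dissipative two-state system, \emph{Rev. Mod. Phys.} 59 (1987).
\bibitem{MS} A. Monteil, F. Santambrogio, Metric methods for heteroclinic connections in infinite-dimensional spaces, \emph{Indiana Univ. Math. J.} 69 (2020).
\bibitem{Mori} H. Mori, Transport, collective motion, and Brownian motion, \emph{Progr. Theoret. Phys.} 33 (1965).
\bibitem{Nelson} E. Nelson, The free Markoff field, \emph{J. Funct. Anal.} 12 (1973).
\bibitem{Shapiro} J. Shapiro, Instantons in a double-well are Poisson distributed, arXiv:2608.23342.
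\bibitem{SimonB} B. Simon, \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}, Princeton Univ. Press, 1974.
\bibitem{SimonT} B. Simon, Semiclassical analysis of low lying eigenvalues, II. Tunneling, \emph{Ann. of Math.} 120 (1984).
\bibitem{YSL} C. Yin, F. M. Surace, A. Lucas, Theory of metastable states in many-body quantum systems, \emph{Phys. Rev. X} 15 (2025).
\end{thebibliography}

\end{document}
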